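\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\pD}{{}^{p}\!D}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Shifted convolution sums over function fields]{A nearby cycles approach to shifted convolution sums over function fields}
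\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power savings in the shifted convolution problem for cusp forms of arbitrary rank over $\F_q(T)$, for every fixed $q$ that is large in terms of the ranks. The only case left out is when both forms are induced from characters of constant field extensions. More generally, we bound correlations of coefficients of $L$-functions along values of separable polynomials of any degree, provided one of the Galois representations involved is non-abelian in a suitable sense. There is no condition on the characteristic or on the ramification.

The proof shows that the relevant cohomology groups vanish in a linear range of degrees. In this range they are controlled by nearby cycles at infinity, and there each pair of roots of the variable polynomial contributes its own savings.
\end{abstract}
\maketitle

\section{Introduction}

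The shifted convolution problem asks for a power savings in the sum
\[ \sum_{m\le x}\lambda_\pi(m)\lambda_{\pi'}(m+h), \]
where $h\neq0$ and $\lambda_\pi,\lambda_{\pi'}$ are the coefficients of the $L$-functions of cusp forms on $GL_r$ and $GL_{r'}$. Over $\mathbb Q$ this is classical for $r=r'=2$ (see \cite{BH}), and Munshi treated $r=3$, $r'=2$ \cite{Munshi} (see \cite{HL} for recent work). When both ranks are at least three, power savings are known, as far as we are aware, only on average over $h$, as in \cite{HS}. For the analogous sums of divisor functions, Walsh has recently obtained the leading asymptotic \cite{Walsh}. The related sums $\sum\lambda_\pi(P(m))$ are understood for quadratic $P$ on $GL_2$ \cite{Blomer,TT}. In higher degree there are logarithmic savings \cite{Woo} and results for random $P$ \cite{CS}.

Over $\F_q[T]$, correlations of many arithmetic functions are known in the limit $q\to\infty$ \cite{ABR,GS}. For fixed $q$, there are results on the binary divisor problem \cite{FLMS}. Sawin and Shusterman treated correlations of the M\"obius function, twin primes and prime values of quadratics when $q$ is a large enough power of the characteristic \cite{SS1,SS2}, and Gou, Wang and Xu treated prime pairs for all large odd $q$ \cite{GWX}. These fixed $q$ results concern functions built from abelian $L$-functions. In this paper we handle cusp forms of every rank, and polynomials of every degree.

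We state the result for Galois representations. Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\mathbb C$, and write $\cM_n$ for the set of monic polynomials of degree $n$ in $\F_q[T]$.

\begin{defi}
A \emph{coefficient datum} is a pair $\rho=(\rho^+,\rho^-)$ of continuous $\Ql$-representations of the absolute Galois group of $\F_q(T)$, unramified almost everywhere and pure of weight $0$. Define $\lambda_\rho$ by
\[ \sum_{f\text{ monic}}\lambda_\rho(f)|f|^{-s}=\frac{L(s,\rho^+)}{L(s,\rho^-)}, \]
where the Euler products run over all finite places, and set $\lambda_\rho(af)=\lambda_\rho(f)$ for $a\in\F_q^\times$. The \emph{rank} of $\rho$ is the dimension of $\rho^+\oplus\rho^-$, and $c(\rho)$ is the rank plus the degree of the Artin conductor of $\rho^+\oplus\rho^-$.
\end{defi}

A single representation is a datum with $\rho^-=0$. The divisor functions and the M\"obius function are examples of $\lambda_\rho$. So is $\lambda_\pi$, by \cite{Laf}, for any cuspidal automorphic representation $\pi$ of $GL_r$ over $\F_q(T)$. (We always take the central character to have finite order, which can be arranged by a twist.)

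\begin{defi}\label{nonabelian}
Let $P\in\F_q[T][X]$ be separable in $X$. We say $\rho$ is \emph{non-abelian along $P$} if, for some root $\xi$ of $P$, the restriction of $\rho^+\oplus\rho^-$ to the absolute Galois group of $\overline\F_q(T,\xi)$ has no one-dimensional quotient.
\end{defi}

\begin{theo}\label{main}
Let $\rho_1,\dots,\rho_k$ be nonzero coefficient data of rank at most $r$, and let $c=\sum_i c(\rho_i)$. Let $P_i=\sum_{j=0}^{d_i}p_{ij}X^j\in\F_q[T][X]$ have degree $d_i\geq1$ in $X$, and let $d=\sum_i d_i$. Assume that $P_1\cdots P_k$ has no repeated root and that $\rho_1$ is non-abelian along $P_1$. Let $n$ satisfy
\begin{equation}\label{n-condition}
\deg p_{ij}<\deg p_{id_i}+(d_i-j)n\quad(j<d_i),\qquad e:=d+\sum_i\deg p_{id_i}\le\frac n{50d}.
\end{equation}
If $q\geq(6dr)^{4000d^3}$, then
\begin{equation}\label{main-sum}
\Bigl|\sum_{F\in\cM_n}\prod_{i=1}^k\lambda_{\rho_i}(P_i(F))\Bigr|\le 6\cdot2^{c}\,q^{\left(1-\frac1{500d^2}\right)n}.
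\end{equation}
\end{theo}

\begin{remark}
For fixed $P_i$, condition \eqref{n-condition} holds for all large $n$. The field may be a prime field or have characteristic $2$, and the $\rho_i$ may be wildly ramified. Up to a constant, $2^c$ is the product of the norms of the conductors raised to the power $\log 2/\log q$. So for large $q$ the conductors may be a large power of the length $q^n$ of the sum. Some condition on $\rho_1$ is needed, since the sum equals $q^n$ when every $\rho_i$ is the trivial character.
\end{remark}

We give three applications. The first is the shifted convolution problem itself.

\begin{cor}\label{shifted}
Let $\pi,\pi'$ be cuspidal automorphic representations of $GL_r,GL_{r'}$ over $\F_q(T)$, with conductors $\mathfrak n,\mathfrak n'$. Assume that $r\geq2$ and that $\pi\not\cong\pi\otimes\zeta^{\deg}$ for $\zeta$ a primitive $r$th root of unity. If $q\geq(12\max(r,r'))^{32000}$, then for $n\geq200$ and all nonzero $h$ of degree less than $n$,
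\[ \sum_{F\in\cM_n}\lambda_\pi(F)\lambda_{\pi'}(F+h)\ll_{r,r'}2^{\deg\mathfrak n+\deg\mathfrak n'}q^{\left(1-\frac1{2000}\right)n}. \]
\end{cor}

The excluded $\pi$ are those induced from a Hecke character of $\F_{q^r}(T)$. The case where $\pi'$ is the dual of $\pi$ is allowed.

\begin{cor}\label{values}
Let $\pi$ be cuspidal on $GL_r$, $r\geq2$, with some local component a twist of the Steinberg representation. Let $P\in\F_q[T][X]$ be separable of degree $d\geq1$. If $q\geq(6dr)^{4000d^3}$, then as $n\to\infty$,
\[ \sum_{F\in\cM_n}\lambda_\pi(P(F))\ll_{\pi,P}q^{\left(1-\frac1{500d^2}\right)n}. \]
If $P(0)\ne0$ and $q\geq(6(d+1)r)^{4000(d+1)^3}$, then
\[ \sum_{F\in\cM_n}\Lambda(F)\lambda_\pi(P(F))\ll_{\pi,P}n^2q^{\left(1-\frac1{500(d+1)^2}\right)n}. \]
\end{cor}

\begin{cor}\label{twins}
Let $L/\F_q(T)$ be a finite Galois extension with perfect Galois group $\Gamma$, let $\mathcal C\subset\Gamma$ be a conjugacy class, and assume $q\geq(24|\Gamma|)^{32000}$. For $h\neq0$ of degree less than $n$, let $\mathcal T$ be the set of $F\in\cM_n$ with $F$ and $F+h$ both prime. Then
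\[ \#\{F\in\mathcal T:\operatorname{Frob}_F\in\mathcal C\}=\frac{|\mathcal C|}{|\Gamma|}\#\mathcal T+O_L\bigl(n^2q^{\left(1-\frac1{2000}\right)n}\bigr). \]
\end{cor}

For odd $q$ we have $\#\mathcal T\gg q^n/n^2$ by \cite{GWX}, so this is a Chebotarev theorem for twin primes.

\medskip
We now outline the proof of Theorem \ref{main}. The sum is the trace of Frobenius on $H^*_c(\A^n,\cK)$ for a sheaf $\cK$ built from symmetric powers. As in \cite{Sawin-short,Sawin-rep}, it suffices to bound the Betti numbers exponentially in $n$ and to show that the cohomology vanishes in a linear range of top degrees. The first is Lemma \ref{betti}, and the second is Proposition \ref{vanishing}.

By Artin's theorem, cohomology in high degree comes from the nearby cycles along the hyperplane at infinity. There the lower order terms of the $P_i$ disappear, and the roots of all the $P_i(F)$ gather in clusters around the roots of one polynomial $G$. The nearby cycles factor over these clusters (Lemma \ref{charts}). In Corollary \ref{shifted}, a simple root of $G$ carries the tensor product of the two Galois representations. This may contain the trivial representation, so simple roots alone need not give any cancellation.

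The cancellation comes from pairs of roots. Near a double root of $G$, two roots of $P_1(F)$ can be exchanged without moving the other roots. We use this to show that the perverse sheaf attached to a pair has no rank one quotient (Lemma \ref{no-quotient}). Convolution with such a sheaf saves one cohomological degree, whatever it is convolved with (Lemma \ref{convolution}). We apply this to linearly many pairs. The clusters that we cannot describe, which include all wild collisions of three or more roots, interact with the pairs only through a commutative group. When that group is too large, the clusters lie on a stratum of large codimension, and we discard it.

\begin{remark}
\begin{enumerate}
\item Several ingredients have precedents. Factorization of nearby cycles over divisors on a curve is central to Schieder's work on the Vinberg degeneration \cite{Schieder}. Our use of perversity to discard deep strata resembles the connectivity estimates of \cite{GKRW}. Deducing vanishing from the trivial action of certain permutations is the method of \cite[Lemma 5.1]{Sawin-rep}. The sources of the Betti number argument are given in \S\ref{ss-betti}.
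\item We have not optimized the constants, and we do not obtain square-root cancellation. The lower bound on $q$ grows with the rank. So for a fixed field we control only finitely many symmetric powers of a given representation, which is not enough for a Sato--Tate law along twin primes.
\end{enumerate}
\end{remark}

\section{Symmetric powers and algebraic geometry}

Except when we take traces, varieties are over $\overline\F_q$ and Tate twists are omitted. For a constructible $\Ql$-complex $K$ on $W$, let $\beta(W,K)=\sum_j\dim H^j_c(W,K)$, and let $\tp(W,K)$ be the largest $j$ with $H^j_c(W,K)\ne0$. If $W$ is partitioned into locally closed pieces, then $\tp(W,K)$ is at most the maximum over the pieces. For a morphism $W\to B$,
\begin{equation}\label{fibers}
\tp(W,K)\le2\dim B+\max_{y\in B}\tp(W_y,K).
\end{equation}

We call a complex $K$ on a smooth variety $W$ of dimension $w$ \emph{admissible} if $K\in\pD^{\le w}$. This means that $\mathcal H^iK$ has support of codimension at least $i$ for each $i$. Admissibility is preserved by smooth pullback, external products, and tensoring with a lisse sheaf. If $K$ is admissible and $\Theta\to W$ is quasi-finite, then
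\begin{equation}\label{trivial}
\tp(\Theta,K)\le w+\dim\operatorname{supp}(K|_\Theta).
\end{equation}

We use three properties of nearby cycles from \cite[\S4]{Illusie}. They are $t$-exact, they commute with duality, and they commute with external products over the base. In particular, the nearby cycles of a sheaf in a smooth family are admissible.

\subsection{$L$-function coefficients and sheaves}

In this subsection we construct the sheaf $\cK$, together with its extension to the hyperplane at infinity.

Identify $\PP^N$ with the space of effective divisors of degree $N$ on $\PP^1$, and let $\sigma:(\PP^1)^N\to\PP^N$ be the sum. For a $\mathbb Z/2$-graded sheaf $E$ on $\PP^1$, set $E^{(N)}=(\sigma_*E^{\boxtimes N})^{S_N}$. All graded tensor products follow the Koszul sign rule. For a family $D$ of divisors of degree $N$, we write $E\langle D\rangle$ for the pullback of $E^{(N)}$. Its stalk at $\sum m_y y$ is $\bigotimes_y\Sym^{m_y}E_y$, and
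\[ E\langle D_1+D_2\rangle=E\langle D_1\rangle\otimes E\langle D_2\rangle\quad\text{if }D_1\text{ and }D_2\text{ are disjoint.} \]

Let $E_i^\pm$ be the middle extension of $\rho_i^\pm$ to $\A^1$, extended by zero to $\PP^1$. Let $E_i=E_i^+\oplus E_i^-$, with $E_i^-$ odd. Comparing Euler factors, the supertrace of Frobenius on $E_i^{(N)}$ at a polynomial $f$ of degree $N$ is $\lambda_{\rho_i}(f)$.

Let $V=H^0(\PP^1,\mathcal O(n-1))$ be the space of polynomials of degree less than $n$. Put $N_i=d_in+\deg p_{id_i}$. For $(G,t)\in V\times\A^1$, define
\[ \tilde P_i(G,t)=t^{d_i}P_i(T^n+G/t)\in H^0(\PP^1,\mathcal O(N_i)). \]
This is a form of degree $d_i$ in $(G,t)$, and the coefficient of $G^jt^{d_i-j}$ is a section of $\mathcal O(N_i-j(n-1))$. By \eqref{n-condition}, it has degree exactly $N_i$ in $T$ when $t\ne0$, with a leading coefficient independent of $G$. For $t=0$ and $G\neq0$,
\[ \dv\tilde P_i(G,0)=d_i\dv G+B_i, \]
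where $B_i$ is $d_i\cdot\infty$ plus the divisor of finite zeros of $p_{id_i}$. Note that $\sum_i\deg B_i=e$.

On $(V\times\A^1)\setminus\{0\}$, define
\[ \cK=\bigotimes_iE_i\langle\dv\tilde P_i(G,t)\rangle. \]
It descends to the projectivization $\PP^n$, and we write $\A^n\subset\PP^n$ for the chart $t=1$. From now on, gradings matter only through the sign rule. Morphisms of sheaves need not respect them.

\begin{lemma}\label{trace}
The left side of \eqref{main-sum} is at most $\beta(\A^n,\cK)\,q^{\tp(\A^n,\cK)/2}$.
\end{lemma}

\begin{proof}
The supertrace of Frobenius on $\cK$ at $G$ is the summand for $F=T^n+G$. The $E_i$ are mixed of weight at most $0$, and hence so is $\cK$. Apply the Lefschetz trace formula and Deligne's theorem \cite[\S3.3]{Weil2} to the even and odd parts of $\cK$.
\end{proof}

\subsection{Auxiliary results}

Here we prove the two estimates that will supply the savings from pairs of roots. For a dense open $U\subset\A^1$, let $U^{(2)}$ be the surface of monic quadratics with roots in $U$. Let $\Delta\subset U^{(2)}$ be the curve of quadratics with a double root.

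\begin{defi}\label{good}
A perverse sheaf $\cP$ on $U^{(2)}$ is \emph{good} if:
\begin{enumerate}
\item $\cP[-2]$ is a lisse sheaf away from $\Delta$, and $\mathcal H^0\cP=0$;
\item for every dense open $U'\subset U$, the restriction of $\cP$ to $U'^{(2)}$ has no quotient $\mathcal N[2]$ with $\mathcal N$ lisse of rank one.
\end{enumerate}
\end{defi}

Let $\cP$ be good. Let $\Pi$ be a commutative algebraic group of dimension $g$, let $\phi:U^{(2)}\to\Pi$ be a morphism, and let $\mathcal F$ be a constructible sheaf on $\Pi$. On $(U^{(2)})^m$, let $\mathcal A_m$ be the tensor product of $\cP^{\boxtimes m}$ with the pullback of $\mathcal F$ under $(Q_j)\mapsto\prod_j\phi(Q_j)$. The trivial bound for its top degree is $2m$.

\begin{lemma}\label{convolution}
We have $\tp((U^{(2)})^m,\mathcal A_m)\le m+g$.
\end{lemma}

\begin{proof}
Define $\gamma:\Pi\times U^{(2)}\to\Pi$ by $\gamma(y,Q)=y\phi(Q)^{-1}$, and let $\mathsf T(K)=R\gamma_!(K\boxtimes\cP)$. The cohomology in question is the stalk of $\mathsf T^m\mathcal F$ at the identity. Since $\mathcal F\in\pD^{\le g}$, it suffices to prove that $\mathsf T(K)\in\pD^{\le1}$ for every simple perverse sheaf $K$.

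The map $\gamma$ is smooth with connected fibers of dimension $2$, so $\mathsf T(K)\in\pD^{\le2}$. Suppose that ${}^p\mathcal H^2\mathsf T(K)$ has a simple quotient $K'$. Adjunction gives a nonzero map $K\boxtimes\cP\to\gamma^*K'[2]$, whose target is simple by \cite[4.2.5--4.2.6]{BBD}. The simple constituents of $K\boxtimes\cP$ are the $K\boxtimes\cP'$ with $\cP'$ a simple constituent of $\cP$. Thus $\gamma^*K'[2]\cong K\boxtimes\cP'$ for one such $\cP'$. By the K\"unneth formula, $\Hom(K\boxtimes\cP,K\boxtimes\cP')=\Hom(\cP,\cP')$, so $\cP'$ is a quotient of $\cP$.

Restricting to $\Pi\times\{Q\}$, we see that $K\otimes\cP'_Q$ is a translate of $K'[2]$. So every stalk $\cP'_Q$ is one-dimensional and lies in degree $-2$. Hence $\cP'$ is the intermediate extension of a rank one local system with no ramification. That is, $\cP'[-2]$ is lisse of rank one, contrary to Definition \ref{good}(2).
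\end{proof}

\begin{lemma}\label{coprime}
Let $\Omega_m\subset(U^{(2)})^m$ be the open set of pairwise coprime tuples. Then $\tp(\Omega_m,\mathcal A_m)\le 3m/2+g$.
\end{lemma}

\begin{proof}
We induct on $m$, for all $U,\cP,\phi,\mathcal F$ at once. The case $m=0$ is clear. By Lemma \ref{convolution} and excision, it suffices to bound the top degree on the complement of $\Omega_m$ by $3m/2+g-1$.

Stratify the complement by the set of $j$ for which $Q_j$ shares a root with another $Q_{j'}$, and by the number of these $Q_j$ that lie in $\Delta$. Say there are $s\geq2$ such indices, and $a$ of these quadratics lie in $\Delta$. Their sets of roots have total size $2s-a$. Each of the sets meets another, so their union has size at most $2s-a-s/2$. Therefore these $s$ quadratics move in a family of dimension at most $3s/2-a$. On this family, $\cP^{\boxtimes s}$ lies in degrees at most $-2s+a$.

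Project the stratum to this family. Each fiber is $\Omega_{m-s}$ for a smaller $U$, with $\mathcal F$ replaced by a translate. By \eqref{fibers} and induction, the top degree on the stratum is at most
\[ (3s-2a)+(-2s+a)+\tfrac32(m-s)+g\le\tfrac32m+g-\tfrac s2\le\tfrac32m+g-1.\qedhere \]
\end{proof}

\subsection{Betti number bounds}\label{ss-betti}

In this subsection we bound $\beta(\A^n,\cK)$ by an exponential whose base depends only on $d$ and $r$. We reduce Betti numbers to Euler characteristics as in Katz \cite{Katz-betti}, using the specialization argument of Wan and Zhang \cite{WZ}. We then compute the Euler characteristics with characteristic cycles. The characteristic cycles of symmetric powers were determined by Sawin \cite[\S2]{Sawin-sup}, and in the tame case also by Orgogozo and Riou \cite{OR}. We need only the associated classes, for which we give a short direct calculation. The answer agrees with Ohmoto's formula in characteristic zero \cite{Ohmoto}.

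Let $SS(K)$ be the singular support \cite{Beilinson} and $CC(K)$ the characteristic cycle \cite{Saito1}, extended to $\Ql$-coefficients by reduction modulo $\ell$ as in \cite{UYZ}. The cycle $CC(K)$ is additive in $K$. Near a point, it depends only on the restriction of $K$ to the strict henselization.

For $W$ smooth and projective, define $cc(K)\in CH_*(W)$ by intersecting $CC(K)$ with the zero section $\mathbb G_m$-equivariantly and setting the equivariant parameter to $-1$. Then $cc(\Ql)=c(TW)\cap[W]$. Saito's theorems give the following.
\begin{enumerate}
\item[(a)] $\deg cc(K)=\chi(W,K)$ \cite[Theorem 7.13]{Saito1}.
\item[(b)] $cc(K\boxtimes K')=cc(K)\times cc(K')$ \cite[Theorem 2.2]{Saito2}.
\item[(c)] If $H$ is a general divisor in a very ample class $L$, then $cc(K|_H)$ pushes forward to $\frac L{1+L}\,cc(K)$ (\cite[Theorem 7.6]{Saito1} and \cite[Lemma 1.3.7]{Saito3}).
\item[(d)] If $f:W\to W'$ is a morphism of smooth projective varieties and $\dim f_\circ SS(K)\le\dim W'$, then $cc(Rf_*K)=f_*cc(K)$ (the main theorem of \cite{Saito3}).
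\end{enumerate}

\begin{lemma}\label{class}
Write $cc(E_i^{(N)})=\sum_jz_j[\PP^j]$. Then $\sum_j|z_j|\le r^N2^{N+c(\rho_i)}$.
\end{lemma}

\begin{proof}
Addition of divisors makes $\bigoplus_NCH_*(\PP^N)$ a ring. It embeds in $\mathbb Q[y,u]$ by sending $[\PP^j]\in CH_*(\PP^N)$ to $y^ju^N/j!$.

First let $E$ be an ungraded sheaf on $\PP^1$, of generic rank $r_0$ and Euler characteristic $\chi$, lisse away from a finite set $\Sigma$. For a partition $\alpha$ of $N$, let $E^\alpha$ be the multiplicity sheaf in $\sigma_*E^{\boxtimes N}$ of the corresponding representation of $S_N$. Its singular support lies in $\Lambda_N=\sigma_\circ(SS(E)^N)$.

Consider a divisor with exactly $s$ distinct points outside $\Sigma$. Over it, $\Lambda_N$ annihilates the $s$ independent tangent vectors given by moving one copy of one of these points. Such divisors form a set of dimension $s$, so $\dim\Lambda_N\le N$. The image of $\Lambda_a\times\Lambda_b$ under addition lies in $\Lambda_{a+b}$. By (b) and (d), the map sending the Schur function $s_\alpha$ to $cc(E^\alpha)$ is therefore a ring homomorphism.

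Let $\psi_m(E)$ be the virtual sheaf on $\PP^m$ corresponding to the $m$th power sum. Power sums are primitive for the coproduct. So $\psi_m(E)$ pulls back to zero on the \'etale chart of disjoint pairs in $\PP^a\times\PP^{m-a}$, for $0<a<m$. Thus its characteristic cycle lies over the divisors $mx$ with $x\in\PP^1$.

If $x\notin\Sigma$, then $E$ is constant on the henselization at $x$. So near $mx$ the cycle equals $r_0\,CC(\psi_m(\Ql))$. It follows that $cc(\psi_m(E))-r_0\,cc(\psi_m(\Ql))$ is a multiple of the class of a point. The multiple is determined by (a), because $\chi(\psi_m(E))$ is the supertrace of an $m$-cycle on $H^*(\PP^1,E)^{\otimes m}$, which is $\chi$.

For the constant sheaf,
\[ \sum_Nc(T\PP^N)\cap[\PP^N]=(1-u)^{-2}\exp\Bigl(\frac{yu}{1-u}\Bigr)=\exp\Bigl(\sum_m(my+2)\frac{u^m}m\Bigr). \]
By Newton's identities, $cc(\psi_m(\Ql))=(my+2)u^m$. Hence $cc(\psi_m(E))=(r_0my+\chi)u^m$.

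Now apply Newton's identities to the symmetric powers of $E_i^+$ and the exterior powers of $E_i^-$. The Euler characteristic formula for curves gives $|\chi(E_i^+)|+|\chi(E_i^-)|\le c(\rho_i)$. So $\sum_Ncc(E_i^{(N)})$ is dominated coefficientwise by $(1-u)^{-c(\rho_i)}\exp(ryu/(1-u))$. This says that $|z_j|\le r^j\binom{N+c(\rho_i)-1}{N-j}$, and we sum over $j$.
\end{proof}

\begin{lemma}\label{complement}
Let $K$ be perverse on a smooth projective variety $W$, and let $s$ be a section of a very ample line bundle $L$. Write $cc_a$ for the part of $cc$ of dimension $a$. Then
\[ \beta(W\setminus\{s=0\},K)\le\sum_a3^a\,|\deg(L^a\,cc_a(K))|. \]
\end{lemma}

\begin{proof}
Let $W_j$ be an intersection of $j$ general divisors in $|L|$, so that $K_j=K|_{W_j}[-j]$ is perverse. For a general section $s'$, let $b_j$ and $\chi_j$ be the dimension of $H^0_c$ and the Euler characteristic of $K_j$ on $W_j\setminus\{s'=0\}$. By Artin's theorem, $H^j_c(W\setminus\{s=0\},K)=0$ for $j<0$. We claim that for $j\geq0$,
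\begin{equation}\label{slices}
\dim H^j_c(W\setminus\{s=0\},K)\le\dim H^0_c(W_j\setminus\{s=0\},K_j)\le b_j.
\end{equation}

The first inequality comes from Deligne's weak Lefschetz theorem \cite[Corollary 3.4.1]{Katz-affine}. In dual form, it says that for a general hyperplane section $H$, the Gysin map from $H^{j-1}_c$ of $K|_H[-1]$ to $H^j_c$ of $K$ is onto when $j\geq1$.

For the second, consider the pencil $s+\theta s'$. Its nonvanishing locus in $W_j\times\A^1$ is affine over $\A^1$, so the compactly supported direct image of $K_j[1]$ lies in $\pD^{\geq0}$. The sheaf $\mathcal H^{-1}$ of this image has no sections with finite support. Its stalk at $\theta=0$ is therefore no larger than its generic stalk.

Applying \eqref{slices} to $K_j$ and $s'$ gives $b_j\le|\chi_j|+\sum_{i>j}b_i$. Hence $\sum_jb_j\le\sum_j2^j|\chi_j|$. Finally, (a) and (c) give $\chi_j=\pm\deg\bigl(L^j(1+L)^{-j-1}cc(K)\bigr)$, so that $|\chi_j|\le\sum_a\binom aj|\deg(L^acc_a(K))|$.
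\end{proof}

\begin{lemma}\label{betti}
We have $\beta(\A^n,\cK)\le6\cdot2^c(6dr)^{8dn}$.
\end{lemma}

\begin{proof}
Let $N=\sum_iN_i$. Let $\mathcal G\subset A=\A^n\times\prod_i\A^{N_i}$ be the graph of the map sending $G$ to the monic multiples of the $\tilde P_i(G,1)$. It is cut out by $N$ equations $f_l=0$ of degree at most $d$. The sheaf $\cK$ is the restriction to $\mathcal G$ of the external product of the $E_i^{(N_i)}$.

The hypersurface $\mathcal Y=\{\sum_ly_lf_l=1\}$ in $A'=A\times\A^N$ is an affine space bundle over $A\setminus\mathcal G$. Two applications of excision give, with coefficients in the external product,
\[ \beta(\mathcal G)\le2\beta(A')+\beta(A'\setminus\mathcal Y). \]
In $W=\PP^{n+N}\times\prod_i\PP^{N_i}$, both $A'$ and $A'\setminus\mathcal Y$ are nonvanishing loci of sections of $L=\mathcal O(d+2,\dots,d+2)$. The external product is perverse up to a shift, since each $E_i[1]$ is perverse and $\sigma$ is finite.

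A product of linear subspaces of total dimension $a$ has $L$-degree at most $((d+2)(k+1))^a\le(6d^2)^a$. By (b) and Lemmas \ref{class} and \ref{complement},
\[ \beta(\mathcal G)\le3\,(18d^2)^{n+2N}\,2^{n+N+1}\,r^N2^{N+c}\le6\cdot2^c(6dr)^{2(n+2N)}. \]
By \eqref{n-condition}, $n+2N\le4dn$.
\end{proof}

\section{Analysis of the nearby cycles}

Let $\Psi$ be the complex of nearby cycles of $\cK$ for the function $t$. It is an admissible complex on $V\setminus\{0\}$. The first lemma of this section reduces our problem to $\Psi$. The second factors $\Psi$ over clusters of roots. The last two extract a good perverse sheaf from the factor attached to a pair of roots. A subscript $0$ denotes the fiber at $t=0$.

\begin{lemma}\label{lefschetz}
We have $\tp(\A^n,\cK)\le\max\bigl(n,\tp(V\setminus\{0\},\Psi)\bigr)$.
\end{lemma}

\begin{proof}
Let $j:\A^n\to\PP^n$ be the inclusion, and let $\mathcal B$ be the restriction of $Rj_*\cK$ to the hyperplane $\PP(V)$. For $i>n$ we have $H^i(\A^n,\cK)=0$ by Artin's theorem, so $H^i_c(\A^n,\cK)$ is a quotient of $H^{i-1}(\PP(V),\mathcal B)$.

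The Leray spectral sequence of the $\mathbb G_m$-torsor $V\setminus\{0\}\to\PP(V)$ shows that
\[ \tp(V\setminus\{0\},\mathcal B)=\tp(\PP(V),\mathcal B)+2. \]
By smooth base change, the pullback of $\mathcal B$ is the derived invariants of inertia on $\Psi$. Inertia has $\ell$-cohomological dimension one, so $\tp(V\setminus\{0\},\mathcal B)\le\tp(V\setminus\{0\},\Psi)+1$. These three statements give the lemma.
\end{proof}

Choose a dense open $U\subset\A^1$ on which the $E_i$ are lisse, and on which the $p_{id_i}$ and the discriminant of $P_1\cdots P_k$ are invertible. The curves $C_i=\{P_i=0\}\subset U\times\A^1$ are disjoint, and their union $C$ is finite \'etale of degree $d$ over $U$. Let $\cE$ be the sheaf on $C$ that restricts on $C_i$ to the pullback of $E_i$. Let $\cW$ be the lisse sheaf on $U$ with stalks
\[ \cW_y=\bigotimes_{z\in C_y}\cE_z. \]

Put $x=X-T^n$, a function on $C$, and let $\cZ\subset C\times V\times\A^1$ be the divisor $G=tx$. The norm of $G-tx$ from $C_i$ to $U$ is a unit times $\tilde P_i(G,t)$. For $t\neq0$, the part of $\cZ$ in $C_i$ maps isomorphically onto $U\cap\dv\tilde P_i$. For $t=0$, the divisor $\cZ$ is the inverse image of $\dv G$.

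\begin{defi}
For $\nu\in\mathbb N^k$, put $|\nu|=\sum_i\nu_i$. A \emph{cluster of type $\nu$} is a tuple $\bD=(D_1,\dots,D_k)$ of effective divisors on $\PP^1$ of degrees $\nu_i$. We write $|\bD|=\sum_iD_i$ and $\cK\langle\bD\rangle=\bigotimes_iE_i\langle D_i\rangle$. The cluster is \emph{simple} if $D_i=d_iA$ for a reduced divisor $A$ on $U$.

Consider the scheme of triples $(t,\bD,f)$, where $\bD$ has type $\nu$, $f$ is a section of $\mathcal O(n-1)$ over $|\bD|$, and $\tilde P_i(f,t)$ vanishes on $D_i$ for each $i$. Let $H_\nu$ be the open subscheme on which it is smooth of relative dimension $|\nu|$ over the $t$-line. Let $\Psi_\nu$ be the nearby cycles of $\cK\langle\bD\rangle$ on $H_\nu$, an admissible complex.

Let $Y=Y(\nu^1,\dots,\nu^m)$ parametrize a nonzero pair $(G,t)$, clusters $\bD^j$ of type $\nu^j$, and a \emph{residual} cluster $\bD'$. We require that $\dv\tilde P_i(G,t)=D'_i+\sum_jD^j_i$ for all $i$, and that $|\bD'|,|\bD^1|,\dots,|\bD^m|$ are pairwise disjoint.
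\end{defi}

\begin{lemma}\label{charts}
Assume $\sum_j|\nu^j|\le n$.
\begin{enumerate}
\item $Y$ is \'etale over $V\times\A^1$. Restricting $G$ to the $|\bD^j|$ defines a smooth morphism $\varrho:Y\to H_{\nu^1}\times_{\A^1}\dots\times_{\A^1}H_{\nu^m}$.
\item Suppose one of the clusters $\bD$ is simple at a point of $Y_0$. Near that point, $\cK\langle\bD\rangle|_{t\neq0}$ extends to a lisse sheaf. Its restriction to $Y_0$ is $\cW\langle A\rangle$, where $A$ is the part of $\dv G$ supported on $|\bD|$.
\item On the open subset of $Y_0$ where the residual cluster is simple, say $D'_i=d_iA'$, we have
\[ \Psi\cong\cW\langle A'\rangle\otimes\varrho^*(\Psi_{\nu^1}\boxtimes\dots\boxtimes\Psi_{\nu^m}). \]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Addition of divisors is \'etale on disjoint tuples, so $Y$ is \'etale over $V\times\A^1$.

Fix triples $(t,\bD^j,f^j)$ with disjoint $|\bD^j|$. The total degree is at most $n$, so the polynomials $G$ restricting to all the $f^j$ form an affine space of dimension $n-\sum_j|\nu^j|$. These spaces form an affine bundle over the scheme of such tuples of triples. For each such $G$, the section $\tilde P_i(G,t)$ vanishes on $\sum_jD^j_i$, and this determines $\bD'$. So $Y$ is open in the bundle.

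The case $m=1$ now shows that the scheme of triples of type $\nu$ is smooth over $\A^1$, of relative dimension $|\nu|$, at every point coming from $Y(\nu)$. Thus $\varrho$ lands in the product of the $H_{\nu^j}$.

(2) Near the given point, the part of $\cZ$ lying over $|\bD|$ is finite and flat over $Y$. Its fiber at the point is the inverse image of $A$ in $C$, which is reduced. So it is \'etale nearby. The tensor product of $\cE$ over its points is the required lisse sheaf.

(3) We have $\cK=\cK\langle\bD'\rangle\otimes\bigotimes_j\cK\langle\bD^j\rangle$. Apply (2) to the first factor. For the remaining factors, use (1), smooth base change, and the compatibility of nearby cycles with external products.
\end{proof}

Let $\nu_*=(2d_1,\dots,2d_k)$, the type of the cluster attached to two roots of $G$. Let $Z$ be the variety of pairs $(Q,f)$, where $Q\in U^{(2)}$ and $f$ generates the ideal $(Q)$ in $\overline\F_q[T]/(Q^d)$. The projection $\kappa:Z\to U^{(2)}$ is smooth with connected nonempty fibers, and $\dim Z=2d$.

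\begin{lemma}\label{pair}
The map $(Q,f)\mapsto(0,(d_i\dv Q)_i,f)$ is an open immersion $Z\to(H_{\nu_*})_0$. After shrinking $U$, there is a distinguished triangle on $Z$
\begin{equation}\label{triangle}
\mathcal D\longrightarrow\Psi_{\nu_*}\longrightarrow\kappa^*\cP[-2]\longrightarrow
\end{equation}
with the following properties. The complex $\mathcal D$ is admissible and supported over $\Delta$. The complex $\cP$ is perverse, satisfies Definition \ref{good}(1), and equals $\cW^{(2)}[2]$ away from $\Delta$.
\end{lemma}

\begin{proof}
Let $Z_1$ be the variety of pairs $(Q,R)$, with $Q\in U^{(2)}$ and $R$ prime to $Q$ of degree at most $n-3$. Setting $G=QR$ makes it \'etale over $V$. It maps injectively to $Y(\nu_*)_0$, so it is open there. The map $Z_1\to Z$ is smooth and surjective with connected fibers, and $Z_1\to(H_{\nu_*})_0$ is smooth by Lemma \ref{charts}(1). Hence $Z\to(H_{\nu_*})_0$ is smooth. It is also injective on points, so it is an open immersion.

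Let $j:U^{(2)}\setminus\Delta\to U^{(2)}$ be the inclusion, and let $\mathcal L=j^*\cW^{(2)}$. By Lemma \ref{charts}(2), $\Psi_{\nu_*}$ and $\kappa^*\mathcal L$ are isomorphic away from $\Delta$ after pullback to $Z_1$. The isomorphism descends to $Z$ because the fibers are connected. By adjunction and smooth base change, we obtain a map
\[ \Psi_{\nu_*}[2d]\longrightarrow\kappa^*Rj_*\mathcal L[2d]. \]
The source lies in $\pD^{\le0}$, and the target is perverse since $j$ is affine. So the map factors through ${}^p\mathcal H^0$ of the source. By \cite[4.2.6.2]{BBD}, a perverse subsheaf of a pullback along a smooth map with connected fibers is itself a pullback. The image of ${}^p\mathcal H^0$ is therefore $\kappa^*\cP[2d-2]$ for a perverse subsheaf $\cP\subset Rj_*\mathcal L[2]$.

This defines \eqref{triangle}. Its second arrow is an isomorphism away from $\Delta$, and is surjective on the top perverse cohomology. So $\mathcal D$ is supported over $\Delta$ and is admissible. Finally, $\mathcal H^0\cP$ is supported at finitely many points of $\Delta$, and we remove their roots from $U$.
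\end{proof}

The next lemma is the only place where we use Definition \ref{nonabelian}.

\begin{lemma}\label{no-quotient}
The perverse sheaf $\cP$ is good.
\end{lemma}

\begin{proof}
Suppose there is a surjection $\cP\to\mathcal N[2]$ over $U'^{(2)}$, with $\mathcal N$ lisse of rank one. Away from $\Delta$ it is a nonzero map $\mathcal L\to\mathcal N$. Pull this back to $U'\times U'$. There it extends across the diagonal to a nonzero map $\varphi$ from $\cW\boxtimes\cW$ to the pullback of $\mathcal N$, since both sheaves are lisse.

Fix $a\in U'$. The stalk of $\varphi$ at $(a,a)$ is a nonzero linear form $\varphi_a$ on
\[ \cW_a\otimes\cW_a=\bigotimes_{z\in C_a}(\cE_z\otimes\cE_z). \]
Let $\tau_z$ be the involution that exchanges the two copies of $\cE_z$ and fixes the other factors. We first show that each $\tau_z$ fixes $\varphi_a$.

Choose $y\in Z_1$ above $(T-a)^2$. Let $M$ be the Milnor fiber at $y$, that is, the geometric generic fiber over the $t$-line of the strict henselization of $Y(\nu_*)$ at $y$. It is regular and connected. Trivialize $\mathcal N$ on the henselization. Composing our surjection with \eqref{triangle} gives a germ at $y$ of $\mathcal H^0R\mathcal Hom(\Psi_{\nu_*},\Ql)$. Nearby cycles commute with duality, so this germ is a homomorphism
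\[ \theta:\cK\langle\bD^1\rangle|_M\longrightarrow\Ql. \]
At a nearby point of $Z_1$ away from $\Delta$, with its two roots ordered, $\theta$ specializes to $\varphi_a$.

Over the henselization, the part of $\cZ$ above $|\bD^1|$ is a disjoint union of finite flat double covers $\cZ_z$, indexed by $z\in C_a$. The sheaf $\cE$ is constant on each. Let $\epsilon_z$ be the sign part of the direct image of $\Ql$ from $\cZ_z$. Then
\begin{equation}\label{signs}
\cK\langle\bD^1\rangle|_M=\bigotimes_{z\in C_a}\Bigl((\cE_z^{\otimes2})^{\tau_z=1}\oplus(\cE_z^{\otimes2})^{\tau_z=-1}\otimes\epsilon_z\Bigr).
\end{equation}

The scheme $\cZ$ is an affine bundle over $C\times\A^1$, so it is smooth over the $t$-line. Its ramification locus over $V\times\A^1$ is the locus where $G-tx$ vanishes to order at least two at the given point of $C$. This is also an affine bundle over $C\times\A^1$, now of relative dimension $n-1$ over the $t$-line. It contains the closed point of $\cZ_z$. Hence $\cZ_z$ is branched along a nonempty divisor of $M$. Since $\cZ_z$ is normal, $\epsilon_z$ is ramified along that divisor.

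For $t\neq0$, two distinct zeros of $G-tx$ on $C$ have distinct images in $U$. Since $n\geq4$, those $G$ for which $G-tx$ has two double zeros form a set of dimension at most $2+(n-4)=n-2$. So the branch divisors for different $z$ have no component in common. Thus every nonempty tensor product of distinct $\epsilon_z$ has nontrivial monodromy, and admits no nonzero map to $\Ql$. It follows that $\theta$ kills every summand of \eqref{signs} containing some $\epsilon_z$. This proves that $\varphi_a$ is fixed by each $\tau_z$.

Now choose $z$ on the component of $C_1$ corresponding to the root $\xi$ of Definition \ref{nonabelian}. Let $\Gamma_z\subset\pi_1(U',a)$ be the stabilizer of $z$. It is the fundamental group of the part of this component above $U'$.

For $g\in\Gamma_z$, let $g_1$ be its action on the first copy of $\cW_a$. The form $\varphi_a$ is an eigenvector of $g_1$, because $\mathcal N$ has rank one. So it is fixed by $g_1\tau_zg_1^{-1}\tau_z$. This operator is $g\otimes g^{-1}$ on $\cE_z\otimes\cE_z$ and is the identity on the other factors. For $g,h\in\Gamma_z$,
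\[ (g\otimes g^{-1})(h\otimes h^{-1})((hg)^{-1}\otimes hg)=ghg^{-1}h^{-1}\otimes1. \]
Hence $\varphi_a$ factors through the coinvariants of the commutator subgroup of $\Gamma_z$ on the first copy of $\cE_z$. If these coinvariants were nonzero, they would have a one-dimensional quotient as a representation of $\Gamma_z$, which Definition \ref{nonabelian} forbids. So $\varphi_a=0$, a contradiction.
\end{proof}

\section{Conclusion}

We can now prove the vanishing statement. It holds for every $q$, and its range does not depend on the ranks or the conductors.

\begin{prop}\label{vanishing}
Under the hypotheses of Theorem \ref{main} on the $\rho_i$, the $P_i$ and $n$,
\[ H^j_c(\A^n,\cK)=0\quad\text{for }j>2n-\frac n{120d^2}. \]
\end{prop}

\begin{proof}
Take $U$ as in Lemma \ref{pair}, and put
\[ b=\Bigl\lfloor\frac n{3d}\Bigr\rfloor,\qquad s_0=\frac n{60d^2}. \]
Let $\tilde V$ parametrize a nonzero $G\in V$ together with effective divisors $A_1,\dots,A_b$ of degree two such that $\sum_jA_j\le\dv G$. It is a finite flat cover of $V\setminus\{0\}$. By the trace map, $H^*_c(V\setminus\{0\},\Psi)$ is a summand of $H^*_c(\tilde V,\Psi)$. By Lemma \ref{lefschetz}, it suffices to prove $\tp(\Theta,\Psi)\le2n-s_0/2$ for each $\Theta$ in a stratification of $\tilde V$.

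Call an index $j$ \emph{free} if $A_j$ lies in $U$ and is disjoint from $\dv G-A_j$. We first stratify by the set $J$ of free indices. Let $m=|J|$. Write $A_j=\dv Q_j$ for $j\in J$, and
\[ G=R\prod_{j\in J}Q_j,\qquad R\in H^0(\PP^1,\mathcal O(n-1-2m)). \]
We refer to the variety of data $(R,(A_j)_{j\notin J})$ that occur as the \emph{base}. It has dimension at most $n-2m$. The fiber over a point of the base consists of all pairwise coprime $Q_j\in U^{(2)}$, $j\in J$, that are prime to $R$.

Write $\dv R=A'+A''$, where $A'$ is the sum of the points of $U$ at which $R$ has a simple zero. Stratify the base so that $A'$ and $A''$ are relative divisors of constant degree. Let $\Theta$ be the inverse image of one such stratum, and let $a=\deg A''$. If $j$ is not free, then $A_j$ contributes at least one point to $A''$, so
\begin{equation}\label{free-count}
m\geq b-a.
\end{equation}

Each point of $A''$ is multiple or lies in the finite set $\PP^1\setminus U$. Hence $\dim\Theta\le n-a/2$. If $a\geq s_0$, the desired bound follows from \eqref{trivial}.

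Suppose then that $a<s_0$. On $\Theta$ we have the following disjoint clusters:
\begin{itemize}
\item the clusters $(d_iA_j)_i$ of type $\nu_*$, for $j\in J$;
\item the cluster $(d_iA''+B_i)_i$, whose type $\nu''$ has $|\nu''|=da+e$;
\item the simple cluster $(d_iA')_i$, which we take as the residual one.
\end{itemize}
By \eqref{n-condition}, $2dm+da+e\le n$. So these clusters define a quasi-finite map from $\Theta$ to the special fiber of a chart $Y$ to which Lemma \ref{charts} applies.

Apply \eqref{triangle} to each factor indexed by $J$ in Lemma \ref{charts}(3). In a neighborhood of the image of $\Theta$, this expresses $\Psi$ as an iterated extension of the complexes
\[ \mathcal G_I=\cW\langle A'\rangle\otimes\varrho^*\bigl(\Psi_{\nu''}\boxtimes\mathcal D^{\boxtimes I}\boxtimes(\kappa^*\cP[-2])^{\boxtimes(J\setminus I)}\bigr),\qquad I\subseteq J. \]
Lemmas \ref{large} and \ref{small} below show that $\tp(\Theta,\mathcal G_I)\le2n-s_0/2$ for every $I$. This proves the proposition.
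\end{proof}

We keep the notation of this proof, and put $s=a+|I|$.

\begin{lemma}\label{large}
If $s\geq s_0$, then $\tp(\Theta,\mathcal G_I)\le2n-s_0/2$.
\end{lemma}

\begin{proof}
The complex $\mathcal G_I$ is admissible, because $\varrho$ is smooth and each external factor is admissible. On its support, $Q_j\in\Delta$ for all $j\in I$. This locus in $\Theta$ has dimension at most $n-a/2-|I|\le n-s/2$. Apply \eqref{trivial}.
\end{proof}

\begin{lemma}\label{small}
If $s<s_0$, then $\tp(\Theta,\mathcal G_I)\le2n-\frac n{24d}$.
\end{lemma}

\begin{proof}
Let $m'=m-|I|$. Fix a point of the base, and fix $Q_j\in\Delta$ for $j\in I$. These data move in a family of dimension at most $n-2m'$. The remaining $Q_j$ range over the variety $\Omega_{m'}$ of Lemma \ref{coprime}, formed for the open set $U'$ obtained by removing from $U$ the roots of $R_I=R\prod_{j\in I}Q_j$. On this fiber, $\cW\langle A'\rangle$ is constant.

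The divisor
\[ D=dA''+\sum_iB_i+d\sum_{j\in I}A_j \]
is now fixed and disjoint from $U'$. Its degree is $g=da+e+2d|I|\le2ds+e$. Let $\Pi$ be the group of units of $\mathcal O_D$, which has dimension $g$. After trivializing $\mathcal O(2)$ on $D$, restriction defines a morphism $\phi:U'^{(2)}\to\Pi$.

By the definition of $\varrho$, the factor $\Psi_{\nu''}\boxtimes\mathcal D^{\boxtimes I}$ depends only on
\[ G|_D=R_I|_D\cdot\prod_{j\in J\setminus I}\phi(Q_j). \]
So it is the pullback of a constructible complex on $\Pi$ along $\prod_j\phi(Q_j)$. (We extend by zero at points of $\Pi$ that do not give points of $H_{\nu''}$.) This complex lies in degrees at most $g$, since $\Psi_{\nu''}\boxtimes\mathcal D^{\boxtimes I}$ is admissible on a variety of dimension $g$.

By Lemma \ref{no-quotient}, we may apply Lemma \ref{coprime} to each of its cohomology sheaves. Allowing for the shifts in $\cP[-2]$, the top degree on the fiber is at most $2m'+(3m'/2+g)+g$. By \eqref{fibers},
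\[ \tp(\Theta,\mathcal G_I)\le2(n-2m')+\tfrac72m'+2g=2n-\tfrac12m'+2g. \]

By \eqref{free-count} we have $m'\geq b-s$, and by \eqref{n-condition} we have $n\geq50d^2$. Therefore
\[ \frac{m'}2-2g\geq\frac n{6d}-\frac12-\frac92ds_0-2e\geq\frac nd\Bigl(\frac16-\frac1{100}-\frac3{40}-\frac1{25}\Bigr)=\frac n{24d}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{trace} and \ref{betti} and Proposition \ref{vanishing}, the sum is at most
\[ 6\cdot2^c(6dr)^{8dn}q^{\,n-n/(240d^2)}. \]
The assumption on $q$ gives $(6dr)^{8d}\le q^{1/(500d^2)}$, and $\frac1{240}-\frac1{500}>\frac1{500}$.
\end{proof}

\section{Verification of the non-abelian condition in special cases}

By Lafforgue's theorem \cite{Laf}, a cuspidal $\pi$ on $GL_r$ corresponds to an irreducible representation $\rho_\pi$ of dimension $r$. It is pure of weight $0$ and has the same local $L$-factors and conductor as $\pi$. Its restriction to the geometric Galois group, or to any open subgroup of that group, is semisimple by Clifford theory.

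\begin{lemma}\label{verify}
Let $r\geq2$.
\begin{enumerate}
\item If $\pi\not\cong\pi\otimes\zeta^{\deg}$ for $\zeta$ a primitive $r$th root of unity, then $\rho_\pi$ is non-abelian along every linear polynomial.
\item If $\pi$ has a local component that is a twist of the Steinberg representation, then $\rho_\pi$ is non-abelian along every nonconstant separable polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose the geometric restriction of $\rho_\pi$ contains a character $\chi$. The stabilizer of $\chi$ is the Galois group of some $\F_{q^m}(T)$, and $\rho_\pi$ is induced from the $\chi$-isotypic subspace, which is irreducible under this stabilizer. On that subspace the geometric group acts by scalars, and the quotient by the geometric group is procyclic. So the stabilizer has abelian image, the subspace is a line, and $m=r$. Then $\rho_\pi\cong\rho_\pi\otimes\zeta^{\deg}$, contrary to assumption.

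(2) Every open subgroup of the geometric Galois group contains an element of inertia that acts by a single unipotent Jordan block. The restriction of $\rho_\pi$ to the subgroup is thus indecomposable. Being semisimple, it is irreducible of dimension $r\geq2$.
\end{proof}

To sum over primes, we need a variant of the main theorem. For a representation $\rho$, define $\Lambda_\rho$ by $\sum_f\Lambda_\rho(f)u^{\deg f}=u\frac d{du}\log L$, where $u=q^{-s}$, taking logarithmic derivatives prime by prime. For the trivial character this is $\Lambda$.

\begin{lemma}\label{primes}
Theorem \ref{main} remains true if, for some indices $i$ with $\rho_i^-=0$, we replace $\lambda_{\rho_i}$ by $\Lambda_{\rho_i}$. For each such $i$, we must double the rank of $\rho_i$ and $c(\rho_i)$, and multiply the bound by $N_i^2$.
\end{lemma}

\begin{proof}
For a root of unity $\theta$, consider the datum $\rho_\theta=(\rho,\rho\otimes\theta^{\deg})$. It is non-abelian along $P$ whenever $\rho$ is. For $f$ of degree $N$, the value $\lambda_{\rho_\theta}(f)$ is a polynomial in $\theta$ of degree at most $N$, whose derivative at $1$ is $-\Lambda_\rho(f)$. This derivative is a fixed linear combination of the values at the $(N+1)$st roots of unity. The absolute values of the coefficients sum to at most $N^2$.
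\end{proof}

\begin{proof}[Proof of Corollaries \ref{shifted}, \ref{values} and \ref{twins}]
For Corollary \ref{shifted}, take $P_1=X$ and $P_2=X+h$, and use Lemma \ref{verify}(1).

For Corollary \ref{values}, take $P_1=P$ and use Lemma \ref{verify}(2). For the sum over primes, also take $P_2=X$ and use Lemma \ref{primes}.

For Corollary \ref{twins}, note that $\Gamma$ has no nontrivial abelian quotient, so the geometric Galois group surjects onto it. Every nontrivial irreducible representation $\rho$ of $\Gamma$ has dimension at least two, and is therefore non-abelian along $X$. By Lemma \ref{primes},
\[ \sum_{F\in\cM_n}\Lambda_\rho(F)\Lambda(F+h)\ll_L n^4q^{\left(1-\frac1{2000}\right)n}. \]
Proper prime powers and ramified primes contribute $O_L(n^2q^{n/2})$. Divide by $n^2$, and expand the indicator function of $\mathcal C$ in irreducible characters.
\end{proof}

\end{document}
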